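\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\inte}{int}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\mm}{\mathfrak m}

\title{Deforming Anosov Diffeomorphisms of the Three-Torus to Linear Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every Anosov diffeomorphism of the three-torus is joined to its linear part by a path of Anosov diffeomorphisms. In fact, the space of Anosov diffeomorphisms in a given homotopy class is homotopy equivalent to the torus of affine maps in that class. The main tool converts an arbitrary isotopy along unstable leaves of dimension at most two into an isotopy that expands those leaves at all times.
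\end{abstract}

\section{Introduction}

This paper determines the homotopy type of the space of Anosov diffeomorphisms in dimension three. An example will show what the problem is.

The matrix
$$
L=\begin{pmatrix}0&0&1\\1&0&-1\\0&1&0\end{pmatrix}
$$
has characteristic polynomial $t^3+t-1$. One root lies in $(0,1)$, and the other two are complex with modulus greater than one. So $L$ contracts a line $E^s$ and expands a plane $E^u$. The induced automorphism of $\T^3=\R^3/\Z^3$ is an \emph{Anosov diffeomorphism}: the tangent bundle is the sum of two invariant subbundles, one uniformly contracted and the other uniformly expanded. The affine maps $L+b$, $b\in\T^3$, are Anosov as well.

Let $f$ be any Anosov diffeomorphism homotopic to $L$. By theorems of Franks and Manning \cite{Franks,Manning}, $f$ is topologically conjugate to $L$, and by a theorem of Waldhausen \cite{Waldhausen}, $f$ is smoothly isotopic to $L$. Neither statement gives a path of Anosov diffeomorphisms from $f$ to $L$. The conjugacy is usually not differentiable, and the isotopy has no reason to be hyperbolic at intermediate times.

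For a hyperbolic matrix $L\in GL_n(\Z)$ and $1\le r\le\infty$, let $\A^r_L$ be the space of $C^r$ Anosov diffeomorphisms of $\T^n$ homotopic to $L$, with the $C^r$ topology. Farrell and Gogolev \cite{FG} proved that this space is homotopy equivalent to $\T^2$ when $n=2$, and that it has infinitely many components when $n$ is large. To our knowledge, even its connectedness has remained open for $n=3$. We settle this case.

\begin{thmx}\label{thm:main}
Let $L\in GL_3(\Z)$ be hyperbolic and let $1\le r\le\infty$. The map
$$
\T^3\to\A^r_L,\qquad b\mapsto L+b,
$$
is a homotopy equivalence. In particular, $\A^r_L$ is path connected.
\end{thmx}

\begin{remark}
\begin{itemize}
\item We make no assumption on the eigenvalues of $L$, and the diffeomorphisms need not admit a dominated splitting into three lines.
\item The paths we construct do not preserve volume. The conservative version of the question is not addressed here.
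\end{itemize}
\end{remark}

Theorem \ref{thm:main} has two immediate consequences.

\begin{corx}\label{cor:paths}
Two Anosov diffeomorphisms of a closed connected three-manifold are joined by a path of Anosov diffeomorphisms if and only if they are homotopic.
\end{corx}

\begin{corx}\label{cor:inclusion}
For hyperbolic $L\in GL_3(\Z)$, the inclusion of $\A^\infty_L$ in the space of all $C^\infty$ diffeomorphisms homotopic to $L$ is a homotopy equivalence. In particular, every isotopy between two smooth Anosov diffeomorphisms of $\T^3$ can be deformed, with fixed endpoints, into a path of Anosov diffeomorphisms.
\end{corx}

The proof for $\T^2$ in \cite{FG} builds on Cawley's description \cite{Cawley} of an Anosov diffeomorphism by two scalar potentials, which can be interpolated. On $\T^3$ one of the invariant foliations has two-dimensional leaves. The derivative along it is a matrix cocycle, and no such description is available.

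We follow instead the scheme that Doucette \cite{Doucette} uses to construct smooth models of fibered partially hyperbolic systems. She first conjugates the hyperbolic part of the dynamics to a linear model. She then uses the homotopy type of the diffeomorphism group of a low-dimensional fiber to turn topological data into smooth data. Finally she recovers an invariant splitting from the dynamics along and across the fibers by a graph transform. We apply this scheme with unstable leaves in place of center fibers. It produces an isotopy from $f$ to a linear model along the unstable leaves, and what remains is to make that isotopy expanding.

This last step is the new ingredient, and it works on tori of any dimension. Let $L\in GL_n(\Z)$ be hyperbolic, with splitting $\R^n=E^u\oplus E^s$. Let $\mathcal C$ be the Banach space of continuous maps $w:\T^n\to E^u$ that have a continuous derivative $Dw$ in the direction of $E^u$. For $w\in\mathcal C$, the map $g_w=L+w$ permutes the linear unstable leaves in the same way as $L$. We write $Dg_w=L|_{E^u}+Dw$ for its derivative along them, and $\mm(A)=\|A^{-1}\|^{-1}$ for the conorm of a linear map. Set
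\begin{align*}
\W&=\{w\in\mathcal C:\ Dg_w\text{ is invertible everywhere}\},\\
\W^+&=\{w\in\W:\ \text{for some }\ell\ge1,\ \mm(Dg_w^\ell)>1\text{ everywhere}\}.
\end{align*}
Both sets are open in $\mathcal C$.

\begin{thmx}\label{thm:patch}
Suppose that $\dim E^u\le2$, and let $Z$ be a sphere of any dimension. If a continuous map $Z\to\W^+$ is homotopic in $\W$ to the constant map $0$, then it is homotopic in $\W^+$ to the constant map $0$.
\end{thmx}

To prove Theorem \ref{thm:patch}, we let the time of the isotopy depend on the point. The strategy is to
\begin{itemize}
\item sweep the torus by a region where the isotopy has been completed, in such a way that every orbit rarely meets the edge of the region, and
\item push the region forward by a large power of $L$, so that the time varies slowly along unstable leaves.
\end{itemize}
Orbits of small period cannot meet the edge rarely, and they are treated beforehand by a planar argument.

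Two ideas here come from other areas. The general position argument that makes the edge rarely visited is the one behind the small boundary property in topological dynamics \cite{Kulesza,Lindenstrauss}. Gaining control by applying the dynamics, with a separate treatment of short closed orbits, is the method of Farrell and Jones \cite{FJ}. We also note that Bowden and Massoni \cite{BM} have smoothed conjugacies between foliations of three-manifolds, a problem close to the one in Section \ref{sec:smoothing}.

Section \ref{sec:prelim} collects the results we quote. In Section \ref{sec:smoothing} we construct the isotopy along unstable leaves. Section \ref{sec:periodic} deals with periodic orbits, and Section \ref{sec:patch} proves Theorem \ref{thm:patch}. Theorem \ref{thm:main} and its corollaries are proved in Sections \ref{sec:main} and \ref{sec:cor}.

\section{Preliminaries about Hyperbolicity and Smoothing}\label{sec:prelim}

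Fix Euclidean norms on $E^u$ and $E^s$ and a number $\lambda\in(0,1)$ such that $\|L^{-1}|_{E^u}\|\le\lambda$ and $\|L|_{E^s}\|\le\lambda$. Let $\pi^u,\pi^s$ be the projections of the splitting. A map defined on $\R^n$ is \emph{periodic} if it is invariant under $\Z^n$. Throughout, $Z$ is a sphere, and objects with a subscript $z\in Z$ depend continuously on $z$.

Let $\widetilde\A^r_L$ be the space of lifts to $\R^n$ of elements of $\A^r_L$. It is an open subset of $L+C^r(\T^n,\R^n)$. The \emph{leaves} of $f\in\widetilde\A^r_L$ are its unstable manifolds in $\R^n$.

\begin{theorem}[\cite{Franks,Manning}]\label{thm:FM}
The linear part of an Anosov diffeomorphism of $\T^n$ is hyperbolic. For $f\in\widetilde\A^r_L$ there is a unique homeomorphism $h$ of $\R^n$ such that $h-\mathrm{id}$ is periodic and $h\circ f=L\circ h$. It depends continuously on $f$, and it maps the leaves of $f$ onto the translates of $E^u$.
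\end{theorem}

We write $h^u=\pi^u\circ h$ and $h^s=\pi^s\circ h$.

\begin{theorem}[\cite{HP,HPS}]\label{thm:HP}
If a $C^2$ Anosov diffeomorphism $f$ has one-dimensional stable bundle, then its unstable bundle is $C^1$. This bundle depends continuously in the $C^1$ topology on $f$ in the $C^2$ topology.
\end{theorem}

This is a case of the $C^r$ section theorem. The following criterion is a version of the graph transform argument in \cite[Proposition 4.3]{Doucette}.

\begin{lemma}\label{lem:criterion}
Let $f$ be a $C^1$ diffeomorphism of a closed manifold $M$, and let $F\subset TM$ be a continuous invariant subbundle. If $Df$ uniformly expands $F$ and uniformly contracts $TM/F$, then $f$ is Anosov.
\end{lemma}

\begin{proof}
Choose a continuous complement $F'$ and write $Df=\left(\begin{smallmatrix}A&C\\0&K\end{smallmatrix}\right)$ on $F\oplus F'$. In adapted metrics, $\|A^{-1}\|<1$ and $\|K\|<1$. The graph of a bundle map $\sigma:F'\to F$ is invariant exactly when $\sigma=A^{-1}((\sigma\circ f)K-C)$. The right side is a contraction in $\sigma$, so there is an invariant complement. It is isomorphic to $TM/F$ and hence is contracted.
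\end{proof}

By \emph{mollifying} a function on $\T^n$ we mean convolving it with a standard smooth approximate identity $\rho_\epsilon$.

\begin{lemma}[Friedrichs]\label{lem:friedrichs}
Let $F$ be a $C^1$ plane field on $\T^n$. If $v$ is continuous and has a continuous derivative along $F$, then $v*\rho_\epsilon\to v$ uniformly, together with the derivative along $F$. The convergence is uniform over compact families of pairs $(F,v)$.
\end{lemma}

\begin{proof}
Finitely many $C^1$ vector fields $V$ span $F$. The operator $v\mapsto V(v*\rho_\epsilon)-(Vv)*\rho_\epsilon$ extends to $C^0$ with norm at most a constant times $\|V\|_{C^1}$. It tends to zero on smooth functions, and therefore uniformly on compact subsets of $C^0$.
\end{proof}

We use three facts from low-dimensional topology. The first two concern diffeomorphism groups.

\begin{theorem}\label{thm:groups}
\begin{enumerate}[(a)]
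\item The inclusion $O(2)\hookrightarrow\Diff^\infty(D^2)$ is a homotopy equivalence \cite{Smale}.
\item The inclusion of the translations in the group of $C^\infty$ diffeomorphisms of $\T^3$ homotopic to the identity is a homotopy equivalence \cite{Waldhausen,Hatcher76,Ivanov,Hatcher83}.
\end{enumerate}
\end{theorem}

The third is the smoothing of surfaces with parameters. Let $Y\subset\R^k$ be open. A \emph{family of embeddings} is a continuous map $x:\R^2\times Y\to\R^2$ such that each $x(\cdot,y)$ is injective. It is \emph{regular} on an open subset of $\R^2\times Y$ if its derivative in the first variable exists, is invertible, and is jointly continuous there.

\begin{theorem}[{\cite[Essays II and V]{KS}; see also \cite{BL}}]\label{thm:KS}
Let $x$ be a family of embeddings that is regular near a closed set $C\subset\R^2\times Y$, and let $K\subset\R^2\times Y$ be compact. There is a compactly supported homotopy, through families of embeddings that are regular near $C$, from $x$ to a family that is regular near $C\cup K$.
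\end{theorem}

In the language of \cite{KS}, one mollifies $x$ near the relevant compact part of $C$ and pulls back the smooth structure of $\R^2\times Y$ by $(x,y)$. This gives a smooth structure sliced over $Y$ that is standard near that part of $C$. Since $\mathrm{Top}(2)/O(2)$ is contractible, it is sliced concordant to the standard structure, and sliced concordance implies isotopy. Because the homotopy has compact support, it does not change the images $x(\R^2,y)$.

\section{Smoothing the conjugacy along the unstable leaves}\label{sec:smoothing}

In this section $n=3$ and $\dim E^u=2$. Let $f_z\in\widetilde\A^\infty_L$ be a family, with conjugacies $h_z$.

A \emph{leaf coordinate} is a family of continuous maps $x_z:\R^3\to E^u$ such that $x_z-\pi^u$ is periodic and $x_z$ maps each leaf of $f_z$ homeomorphically onto $E^u$. It is \emph{regular} if its derivative along the leaves exists, is invertible, and is continuous on $\R^3\times Z$. By Theorem \ref{thm:FM}, $h^u_z$ is a leaf coordinate. The operation
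$$
x_z\longmapsto x_z^*:=L^{-1}\circ x_z\circ f_z
$$
preserves leaf coordinates and regularity, and it fixes $h^u_z$.

\begin{prop}\label{prop:coordinate}
There is a regular leaf coordinate $x_z$, of class $C^\infty$ and continuous in $z$ in the $C^\infty$ topology, that is homotopic to $x_z^*$ through regular leaf coordinates.
\end{prop}

\begin{proof}
The unstable manifolds of the maps $f_z$ foliate $\T^3\times Z$. Cover this space by finitely many compact sets $K_i$, each contained in a foliation chart $\R^2\times Y_i$ that is $C^1$ along the plaques. Start with $h^u_z$ and apply Theorem \ref{thm:KS} in each chart in turn, taking for $C$ the part of $K_1\cup\dots\cup K_{i-1}$ in that chart. Extend each modification periodically. It does not change the image of any plaque, so we always have a leaf coordinate. We end with a regular leaf coordinate homotopic to $h^u_z$.

Now mollify $x_z-\pi^u$. By Theorem \ref{thm:HP} and Lemma \ref{lem:friedrichs}, the straight-line homotopy to a fine mollification consists of local diffeomorphisms on each leaf. They are at bounded distance from $h^u_z$, so they are proper, and hence they are diffeomorphisms onto $E^u$. This gives the smooth $x_z$.

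Since $x_z$ is homotopic to $h_z^u$, so is $x_z^*$. Thus $x_z^*$ and $x_z$ are joined by a path of leaf coordinates, which we take to be constant near its ends and extend constantly to $\R$. Repeat the first paragraph for the compact set $\T^3\times Z\times[0,1]$, always including the two ends in $C$. The path becomes a path of regular leaf coordinates, and its endpoints move through regular leaf coordinates. Concatenation gives the required homotopy.
\end{proof}

\section{Making the isotopy expanding on periodic leaves}\label{sec:periodic}

In this section and the next we work in the setting of Theorem \ref{thm:patch}. We are given $w^t_z\in\W$, $t\in[0,1]$, with $w^0_z\in\W^+$ and $w^1_z=0$. For $w\in\W$, the map $g_w$ is a proper local diffeomorphism from each leaf to another leaf. It is therefore a diffeomorphism between them, and a homeomorphism of $\T^n$.

After mollifying and reparametrizing, we may assume that $w^t_z$ is smooth on $\T^n$, continuous in $(z,t)$ in the $C^\infty$ topology, and independent of $t$ on $[0,\frac14]$ and on $[\frac12,1]$. Write $g^t_z=L+w^t_z$. By compactness there are $c,C_0,C>0$ such that
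\begin{equation}\label{eq:constants}
\mm\big(D(g^i_z)^\ell\big)\ge e^{c\ell-C_0}\quad(i=0,1,\ \ell\ge0),
\qquad \mm(Dg^t_z)\ge e^{-C}.
\end{equation}

We begin with two lemmas about a single leaf. These are the only places in the proof of Theorem \ref{thm:patch} where $\dim E^u\le2$ is used. Let $\B$ be the closed unit ball of $E^u$. A smooth embedding $e:\B\to E^u$ is \emph{trapping} for a map $G$ if $G(e(\B))\subset e(\inte\B)$.

\begin{lemma}\label{lem:trapping}
Let $G$ be a linear automorphism of $E^u$ with $\|G\|<1$. Every family $e_z$ of trapping embeddings for $G$ is homotopic, through such families, to a family of linear isometries of $\B$.
\end{lemma}

\begin{proof}
In dimension one, trapping is given by linear inequalities in the endpoints. So we can interpolate linearly between $e_z$ and $\pm\mathrm{id}$, choosing the sign by orientation.

In dimension two, the annulus between $\partial\B$ and $G(\partial\B)$ is a fundamental domain for $G$ on $E^u\setminus\{0\}$. Hence there is a homeomorphism $\zeta:E^u\to\C$, a diffeomorphism away from $0$, that sends $\B$ to the closed unit disc and conjugates $G$ to $J(\xi)=\xi/2$ or $J(\xi)=\bar\xi/2$. The domain $\Omega_z=\zeta(e_z(\inte\B))$ contains $0$ and has smooth boundary, and $J(\overline{\Omega}_z)\subset\Omega_z$.

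Let $R_z:\Delta\to\Omega_z$ be the Riemann map with $R_z(0)=0$ and $R_z'(0)>0$. It is smooth up to the boundary and depends continuously on $z$. The map $R_z^{-1}JR_z$ is holomorphic or antiholomorphic, fixes $0$, and has relatively compact image in $\Delta$. By the Schwarz lemma it sends each closed disc $\rho\overline\Delta$ into $\rho\Delta$. As $J$ commutes with real dilations, it sends the closure of each domain
$$
\rho^{-1}R_z(\rho\Delta),\qquad 0<\rho\le1,
$$
into that domain. As $\rho\to0$ these domains converge smoothly to a round disc centered at $0$, which we then dilate to $\Delta$.

Transport this deformation of boundary curves back by $\zeta^{-1}$ and apply the isotopy extension theorem. This deforms $e_z$ through trapping embeddings to a family of diffeomorphisms of $\B$. Theorem \ref{thm:groups}(a) finishes the proof.
\end{proof}

\begin{lemma}\label{lem:plane}
Let $G$ be as in Lemma \ref{lem:trapping}, and let $G^t_z$ be a continuous family of smooth diffeomorphisms of $E^u$ such that
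\begin{enumerate}[(i)]
\item $|G^t_z(v)-Gv|$ is uniformly bounded;
\item $G^t_z=G^0_z$ for $t\le\frac14$, and $G^t_z=G$ for $t\ge\frac12$;
\item $\|D(G^0_z)^j\|\to0$ uniformly on $E^u\times Z$ as $j\to\infty$.
\end{enumerate}
Then there is a continuous family of smooth diffeomorphisms $\psi^{t,\rho}_z$ of $E^u$, $\rho\in[0,1]$, with the following properties. They are supported in a fixed ball. They equal the identity when $\rho=0$ or $t\notin(\frac18,\frac78)$. Finally,
$$
\|D(\psi^{t,1}_z\circ G^t_z)^j(v)\|\to0\quad\text{as }j\to\infty,
$$
uniformly in $(z,t)$ and in $v$ in compact sets.
\end{lemma}

\begin{proof}
By (iii), $G^0_z$ has a unique fixed point $o_z$. Choose an inner product, continuous in $z$, for which $DG^0_z(o_z)$ is a contraction. A small ball about $o_z$ for this inner product has an affine parametrization $\iota_z:\B\to E^u$, continuous in $z$, such that $\iota_z^{-1}G^0_z\iota_z$ maps $\B$ into $\inte\B$ with derivative of norm less than one.

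Put $e_z=(G^0_z)^{-k}\circ\iota_z$, so that $e_z^{-1}G^0_ze_z=\iota_z^{-1}G^0_z\iota_z$. By (iii), the distance from $G^0_z(e_z(\B))$ to the complement of $e_z(\inte\B)$ tends to infinity with $k$. By (i), for large $k$ the embedding $e_z$ is then trapping for every $G^t_z$. Also by (i), all orbits of all the maps $G^t_z$ enter a fixed ball, and for large $k$ this ball lies in $e_z(\inte\B)$.

Set $e^t_z=e_z$ for $t\le\frac12$. On $[\frac12,\frac34]$ let $e^t_z$ be the homotopy of Lemma \ref{lem:trapping}, and keep it constant for $t\ge\frac34$. Then $e^t_z$ is trapping for $G^t_z$. Every $G^t_z$-orbit enters $e^t_z(\inte\B)$ after a number of steps that is uniformly bounded on compact sets of initial points. The maps
$$
\widehat G^t_z=(e^t_z)^{-1}G^t_z\,e^t_z
$$
send $\B$ into $\varrho\B$ for some fixed $\varrho<1$. Their derivatives are bounded by some $\Lambda\ge1$, and have norm less than one when $t\le\frac14$ or $t\ge\frac34$.

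Cut off the vector field $-v$ between $\varrho\B$ and $\partial\B$. Its flow gives diffeomorphisms $b_\kappa$ of $\B$, $0<\kappa\le1$, such that $b_1=\mathrm{id}$, each $b_\kappa$ is the identity near $\partial\B$, and $b_\kappa(v)=\kappa v$ on $\varrho\B$. Choose a continuous function $\kappa(t)\in(0,1]$ equal to $1$ outside $(\frac18,\frac78)$ and to $1/(2\Lambda)$ on $[\frac14,\frac34]$. Define
$$
\psi^{t,\rho}_z=e^t_z\circ b_{\kappa(t)^\rho}\circ(e^t_z)^{-1},
$$
extended by the identity. An orbit of $\psi^{t,1}_zG^t_z$ follows $G^t_z$ until it enters $e^t_z(\B)$. There the map is conjugate by $e^t_z$ to $\kappa(t)\widehat G^t_z$, which is a uniform contraction of $\B$.
\end{proof}

We now return to the torus. Let $\Gamma_P$ be the finite set of periodic points of $L$ of period at most $P$. Suppose that a homotopy $w^t_z$ satisfies $|w^t_z|\le K$, and put
$$
D=K\lambda/(1-\lambda).
$$
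Given $\sigma:\Gamma_P\to[0,1]$ and $z\in Z$, a \emph{$\sigma$-string of length $\ell$} is a sequence $p_j=\gamma_j+v_j$, $0\le j\le\ell$, with $\gamma_j=L^j\gamma_0\in\Gamma_P$, $v_j\in E^u$, $|v_j|\le D$, and
$$
v_{j+1}=Lv_j+w_z^{\sigma(\gamma_j)}(p_j).
$$
The string is \emph{expanding} if the composition of the derivatives $Dg_z^{\sigma(\gamma_j)}(p_j)$, $0\le j<\ell$, has conorm greater than one.

In the next proposition it is essential that $C_1$ does not depend on $P$.

\begin{prop}\label{prop:periodic}
There are constants $K$ and $C_1$ such that, for every $P$, the homotopy $w^t_z$ can be replaced by a homotopy in $\W$ with the same endpoints and the following properties.
\begin{enumerate}[(a)]
\item It is smooth in $t$, with $\partial_tw^t_z$ continuous, and it is independent of $t$ on $[0,\frac1{10}]$ and on $[\frac9{10},1]$.
\item $|w^t_z|\le K$ and $\mm(Dg^t_z)\ge e^{-C_1}$ everywhere.
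\item There are an integer $\ell_0$ and a continuous path of functions $\sigma^\theta:\Gamma_P\to[0,1]$, from $\sigma^0\equiv0$ to $\sigma^1\equiv1$, such that every $\sigma^\theta$-string of length $\ell_0$ is expanding, for all $\theta$ and $z$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $p_*$ with $c(p_*-1)>3C_0+C$. Call a periodic orbit of $L$ \emph{short} if its period is less than $p_*$. There are finitely many short orbits, and we may assume that $P\ge p_*$.

Choose a base point $\gamma$ on each short orbit, and let $p$ be its period. Let $F^t_z:E^u\to E^u$ be the return map to the leaf of $\gamma$, that is, the composition of the maps $v\mapsto Lv+w^t_z(L^j\gamma+v)$ for $0\le j<p$. The inverses $G^t_z=(F^t_z)^{-1}$ satisfy the hypotheses of Lemma \ref{lem:plane} with $G=L^{-p}|_{E^u}$. Let $\psi^{t,\rho}_z$ be the resulting diffeomorphisms, and let $R$ bound their supports for all base points.

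Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For small $\epsilon$, the slabs
$$
\{\gamma+v^u+v^s:\ |v^u|\le R,\ |v^s|\le2\epsilon\}
$$
around the base points are embedded and disjoint. Let $\Psi^t_z$ act on each slab by
$$
\gamma+v^u+v^s\longmapsto\gamma+\psi_z^{t,\chi(|v^s|/\epsilon)}(v^u)+v^s,
$$
and as the identity elsewhere. Replace $g^t_z$ by $g^t_z\circ(\Psi^t_z)^{-1}$. This is a homotopy in $\W$ with the same endpoints. Only derivatives along $E^u$ enter in (b), so (b) holds with constants $K,C_1$ independent of $\epsilon$. We choose them so that both inequalities are strict. This also fixes $D$.

Now let $P$ be given. Distinct periodic points lie on distinct leaves. So for small $\epsilon$, the $2\epsilon$-thickenings in the direction $E^s$ of the plaques of radius $\max(R,D)$ about the points of $\Gamma_P$ are embedded and pairwise disjoint. On the plaques of radius $D$, the only effect of $\Psi^t_z$ is then to apply $\psi^{t,1}_z$ at each base point.

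On a short orbit, take $\sigma^\theta\equiv\theta$. Between its first and last visits to the leaf of the base point, a string is an orbit segment of $(\psi^{\theta,1}_zG^\theta_z)^{-1}$ that ends in the ball of radius $D$. By Lemma \ref{lem:plane}, all sufficiently long strings are expanding.

On an orbit of period $p\ge p_*$, raise the values of $\sigma$ from $0$ to $1$ one point at a time, in the order of the orbit. At every moment they have the form $(1,\dots,1,t,0,\dots,0)$. A string of length $p$ follows the unmodified maps. It consists of at most three orbit segments of $g^0_z$ or $g^1_z$ and one further step. By \eqref{eq:constants}, its conorm is at least $e^{c(p-1)-3C_0-C}>1$. Thus (c) holds when $\ell_0$ is a large common multiple of the periods.

Finally, mollify in $t$ to obtain (a). This is an arbitrarily small change in $\mathcal C$. It preserves (b), and it preserves (c) because the strings of length $\ell_0$ form a compact set and limits of strings are strings.
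\end{proof}

\section{Letting the time of the isotopy depend on the point}\label{sec:patch}

We now prove Theorem \ref{thm:patch}. With $c,C_0$ from \eqref{eq:constants} and $C_1$ from Proposition \ref{prop:periodic}, set
$$
B=c+C_0+C_1+1,\qquad\varepsilon=\frac{c}{2B}.
$$
Choose integers $N$ and then $P$ such that
\begin{equation}\label{eq:NP}
\frac2N\le\frac\varepsilon3,\qquad\frac{(N+1)(n+1)}{P}\le\frac\varepsilon3.
\end{equation}
Write $\Gamma=\Gamma_P$, and let $w^t_z$, $\sigma^\theta$ and $\ell_0$ be given by Proposition \ref{prop:periodic} for this $P$.

We will construct a path of smooth functions $\tau:\T^n\to[0,1]$ from $0$ to $1$, and an integer $m$, such that all the maps
\begin{equation}\label{eq:patched}
w_{z,\tau}(p)=w_z^{\tau(L^{-m}p)}(p)
\end{equation}
belong to $\W^+$. Since $w_{z,0}=w^0_z$ and $w_{z,1}=0$, this proves the theorem.

\subsection{The path of functions}

Let $y_j=L^jy_0$, $j\in\Z$, be an orbit of $L$. Call the step $j$ \emph{steady} for $\tau$ if $\tau(y_j)=\tau(y_{j+1})\in\{0,1\}$, and \emph{unsteady} otherwise. We aim to make unsteady steps rare.

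We first work near $\Gamma$. For $\gamma\in\Gamma$ let
$$
Q_\gamma(r)=\{\gamma+v^u+v^s:\ |v^u|\le r,\ |v^s|\le r\},\qquad Q(r)=\bigcup_{\gamma\in\Gamma}Q_\gamma(r).
$$
Let $\Lambda_0$ bound the norms of $L^{\pm1}$ on $E^u$ and $E^s$. Choose $r_0$ so that the boxes $Q_\gamma(\Lambda_0r_0)$ are embedded and disjoint. A \emph{passage} of an orbit is a maximal interval of times spent in $Q(r_0)$. During a passage, each step multiplies $|v^s|$ by at most $\lambda$ and $|v^u|$ by at least $\lambda^{-1}$.

For $0<a\le r<r_0/(2\Lambda_0)$, define
$$
\beta_a(\gamma+v^u+v^s)=\chi(|v^s|/a)\,\chi(|v^u|/r)
$$
on $Q(r_0)$, and $\beta_a=0$ elsewhere. Call a passage \emph{active} if $\beta_a$ does not vanish identically on it. Following the orbit backward from a point where $\beta_a\ne0$ shows that an active passage has length at least
$$
T(a)=\frac{\log(r_0/2a)}{\log\Lambda_0}.
$$
Hence an interval of $\ell$ times meets at most $\ell/T(a)+2$ active passages.

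During a passage, each of the two factors of $\beta_a$ is monotone and lies in $(0,1)$ at most $k_0=\lceil\log2/\log\lambda^{-1}\rceil$ times. So an active passage contains at most $4k_0+2$ unsteady steps for $\beta_a$, and there are no others. Fix $r$ so small that
\begin{equation}\label{eq:r}
\frac{4k_0+2}{T(r)}\le\frac\varepsilon3.
\end{equation}

Away from $\Gamma$ we use general position.

\begin{lemma}\label{lem:generic}
There is a smooth function $u:\T^n\to\R$ such that, for $y\notin\Gamma$, no value occurs more than $n+1$ times among $u(y),u(Ly),\dots,u(L^{P-1}y)$.
\end{lemma}

\begin{proof}
Let $U$ be a finite-dimensional space of trigonometric polynomials that can take arbitrary values at any $n+2$ distinct points. Fix $0<j_1<\dots<j_{n+1}<P$. For $y\notin\Gamma$ the points $y,L^{j_1}y,\dots,L^{j_{n+1}}y$ are distinct. Therefore
$$
U\times(\T^n\setminus\Gamma)\to\R^{n+1},\qquad(u,y)\mapsto\big(u(L^{j_i}y)-u(y)\big)_{i=1}^{n+1},
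$$
is a submersion. Its zero set has dimension $\dim U-1$, so it projects to a null set in $U$. Choose $u$ outside the finitely many null sets so obtained. Since $\T^n\setminus\Gamma$ is invariant, this $u$ has the required property.
\end{proof}

The set $K'=\bigcup_{|i|\le N}L^i(\T^n\setminus\inte Q(r))$ is compact and disjoint from $\Gamma$. So there is $\delta>0$ such that, for all $y\in K'$ and $0<j_1<\dots<j_{n+1}<P$,
\begin{equation}\label{eq:delta}
\max_i|u(L^{j_i}y)-u(y)|>2\delta.
\end{equation}
Let $\varphi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Put
$$
\alpha_s(y)=1-\prod_{i=0}^{N-1}\left(1-\varphi\Big(\frac{s-u(L^{-i}y)}{\delta}\Big)\right).
$$
Then $\alpha_s\equiv0$ for $s=\min u-\delta$, and $\alpha_s\equiv1$ for $s=\max u+\delta$.

Our path has three stages. It depends on a number $a_1\in(0,r]$ that will be chosen last.
\begin{enumerate}[(I)]
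\item $\tau=\sigma^\theta(\gamma)\,\beta_{a_1}$ on each $Q_\gamma(r_0)$ and $\tau=0$ elsewhere, as $\theta$ goes from $0$ to $1$.
\item $\tau=\beta_a$, as $a$ goes from $a_1$ to $r$.
\item $\tau=1-(1-\beta_r)(1-\alpha_s)$, as $s$ goes from $\min u-\delta$ to $\max u+\delta$.
\end{enumerate}

\begin{lemma}\label{lem:rare}
There is a constant $C_2$ such that, in stages (II) and (III), any $\ell$ consecutive steps of any orbit of $L$ include at most $\varepsilon\ell+C_2$ unsteady steps.
\end{lemma}

\begin{proof}
All counts are up to additive constants independent of the orbit. By \eqref{eq:r}, at most $\varepsilon\ell/3$ steps are unsteady for $\beta_a$. This deals with stage (II).

In stage (III), suppose that the step $j$ is unsteady for $\tau$ but steady for $\beta_r$. Then $\beta_r(y_j)=\beta_r(y_{j+1})=0$, and the step is unsteady for $\alpha_s$. There are two possibilities.

The first is that exactly one of $\alpha_s(y_j)$, $\alpha_s(y_{j+1})$ equals $1$. The set $\{j:\alpha_s(y_j)=1\}$ is a union of intervals of length $N$, so this happens at most $2\ell/N$ times.

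The second is that one of these two values lies in $(0,1)$. Then $|u(y_i)-s|<\delta$ for some $i$ with $j-N<i\le j+1$. Moreover $y_i\in K'$, because $y_j\notin Q(r)$. By \eqref{eq:delta}, any $P$ consecutive times include at most $n+1$ times $i$ with these two properties. Each accounts for at most $N+1$ steps $j$. The lemma now follows from \eqref{eq:NP}.
\end{proof}

\subsection{Expansion along the path}

The derivatives along $E^u$ of all the functions $\tau$ are bounded by a constant $\Lambda_1$ independent of $a_1$, because $a$ affects only the direction $E^s$. Choose $m$ to be a common multiple of the periods in $\Gamma$, so large that
\begin{equation}\label{eq:m}
\Lambda_1\lambda^mD\le\tfrac1{10},\qquad\lambda^mD<\tfrac r2,\qquad
\Lambda_1\lambda^m\sup|\partial_tw^t_z|\le e^{-C_1}-e^{-C_1-1}.
\end{equation}

Fix $z$ and $\tau$, and write $w=w_{z,\tau}$ and $g=L+w$. At a point $p$, with $t=\tau(L^{-m}p)$, differentiation of \eqref{eq:patched} gives
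\begin{equation}\label{eq:derivative}
Dg(p)=Dg^t_z(p)+\partial_tw^t_z(p)\otimes\big(D\tau(L^{-m}p)\circ L^{-m}|_{E^u}\big).
\end{equation}
By \eqref{eq:m}, $\mm(Dg)\ge e^{-C_1-1}$ everywhere. In particular $w\in\W$.

Let $(p_j)$ be an orbit of $g$. Put
$$
\xi_j=\sum_{i\ge0}L^{-i-1}w(p_{j+i})\in E^u,\qquad q_j=p_j+\xi_j.
$$
Then $|\xi_j|\le D$ and $q_{j+1}=Lq_j$. We call $(q_j)$ the \emph{shadow} of the orbit. Let $y_j=L^{-m}q_j=q_{j-m}$. The points $L^{-m}p_j$ and $y_j$ lie on one leaf, at distance at most $\lambda^mD$. Thus
$$
|\tau(L^{-m}p_j)-\tau(y_j)|\le\tfrac1{10}.
$$
Proposition \ref{prop:periodic}(a) and \eqref{eq:derivative} now give the following fact:
\begin{equation}\label{eq:pure}
\text{if }\tau(y_j)=i\in\{0,1\},\text{ then }g(p_j)=g^i_z(p_j)\text{ and }Dg(p_j)=Dg^i_z(p_j).
\end{equation}

\medskip\noindent\textit{Stages (II) and (III).}
Suppose that $I$ of the steps $0,\dots,\ell-1$ of $(y_j)$ are unsteady. The other steps form at most $I+1$ intervals. On each of them, by \eqref{eq:pure}, $(p_j)$ is an orbit segment of $g^0_z$ or of $g^1_z$. By \eqref{eq:constants} and Lemma \ref{lem:rare},
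\begin{align*}
\log\mm(Dg^\ell(p_0))&\ge c(\ell-I)-C_0(I+1)-(C_1+1)I\\
&=c\ell-C_0-BI\ \ge\ \tfrac c2\ell-C_0-BC_2.
\end{align*}
This is positive for large $\ell$, so $w\in\W^+$.

\medskip\noindent\textit{Stage (I).}
There are $\eta\in(0,r/2)$ and $c_1>0$, independent of $a_1$, $z$ and $\theta$, with the following property. Suppose that for $\ell_0$ consecutive times $j$ we have $q_j\in Q_{\gamma_j}(\eta)$, where $(\gamma_j)$ is an orbit in $\Gamma$, and that $g$ agrees with $g_z^{\sigma^\theta(\gamma_j)}$ at $p_j$ together with its derivative along the leaf. Then the derivative over these $\ell_0$ steps has conorm at least $e^{c_1\ell_0}$. Indeed, as $\eta\to0$ such segments accumulate only on $\sigma^\theta$-strings, with $v_j=-\xi_j$. These form a compact set and are expanding by Proposition \ref{prop:periodic}(c).

Assume that $a_1\le\eta$, and choose $k_1$ with $2r\lambda^{k_1}\le\eta$. Consider an active passage of $(y_j)$, following an orbit $(\gamma_j)$ in $\Gamma$. Let $J$ be the interval of times in this passage at which $|v^s|<2a_1$ and $|v^u|<2r$. Outside the union of these intervals $J$ we have $\tau(y_j)=0$, so \eqref{eq:pure} applies.

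Remove from $J$ its first $k_0$ and its last $m+k_1$ times, when it has such ends. At each remaining time $j$, both $y_j$ and $q_j=y_{j+m}$ have $|v^s|\le a_1$ and $|v^u|\le\eta$. Both lie in $Q_{\gamma_j}(\eta)$, since $m$ is a multiple of the period. As $\eta+\lambda^mD<r$, the function $\tau$ equals $\sigma^\theta(\gamma_j)$ near $L^{-m}p_j$ in its leaf. So the property above applies to every block of $\ell_0$ consecutive remaining times.

Suppose that the times $0,\dots,\ell-1$ meet $k$ active passages. These times then split into at most $k+1$ orbit segments of $g^0_z$, some blocks of length $\ell_0$ as above, and at most $k(k_0+k_1+m+\ell_0)$ other steps. With $c_2=\min(c,c_1)$, we obtain
$$
\log\mm(Dg^\ell(p_0))\ge c_2\ell-C_3(k+1),\qquad k\le\frac{\ell}{T(a_1)}+2,
$$
where $C_3$ depends on $m$ but not on $a_1$. Choose $a_1$ so small that $T(a_1)\ge2C_3/c_2$. The right side is then at least $c_2\ell/2-3C_3$, so $w\in\W^+$.

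The map \eqref{eq:patched} depends continuously in $\mathcal C$ on $z$ and on the position along the path. This completes the proof of Theorem \ref{thm:patch}. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

The covering $\widetilde\A^r_L\to\A^r_L$ has deck group $\Z^3$, and it restricts to the universal covering of the torus of affine maps. Both spaces are metrizable manifolds modeled on Banach or Fr\'echet spaces, so they have the homotopy type of CW complexes \cite{Palais}. It is therefore enough to show that every family $f_z\in\widetilde\A^r_L$ parametrized by a sphere $Z$, including $S^0$, is null-homotopic.

The Anosov property is $C^1$ open. Mollifying $f-L$ shows that we may take the $f_z$ to be smooth, and that it suffices to find a null-homotopy in $\widetilde\A^1_L$. After replacing all maps by their inverses if necessary, we may assume that $\dim E^u=2$. All the constructions below are continuous in $z$, and we drop it from the notation.

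\subsection{Linearizing the unstable direction}

Let $x$ be the leaf coordinate of Proposition \ref{prop:coordinate}, and let $x^t$ be a homotopy of regular leaf coordinates from $x^0=x^*$ to $x^1=x$. The map
$$
\Phi=(x,h^s):\R^3\to E^u\oplus E^s
$$
commutes with integer translations and is a continuous bijection, so it is a homeomorphism. It maps the leaves of $f$ diffeomorphically onto the translates of $E^u$. Define $w^t\in\mathcal C$ by
$$
w^t\circ\Phi=L(x^t-x).
$$
Along leaves, $L+Dw^t=L\circ Dx^t\circ(Dx)^{-1}$, so $w^t\in\W$. We have $w^1=0$ and $\Phi f\Phi^{-1}=L+w^0$, so $w^0\in\W^+$. Theorem \ref{thm:patch} gives a homotopy $\bar w^\theta$ in $\W^+$ from $w^0$ to $0$.

We must turn this homotopy into a path of diffeomorphisms. For $p\in\R^3$ and $v\in E^u$, let $p\oplus v$ be the point in the leaf of $p$ with $x(p\oplus v)=x(p)+v$. This action of $E^u$ is generated by the vector fields tangent to the leaves that are dual to $dx$. By Theorem \ref{thm:HP} they are $C^1$, so the action is $C^1$, and it depends continuously on $z$ in the $C^1$ topology. We have
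$$
\Phi^{-1}(L+\bar w^\theta)\Phi(p)=f(p)\oplus v^\theta(p),\qquad v^\theta=(\bar w^\theta-w^0)\circ\Phi.
$$
The periodic function $v^\theta$ is continuously differentiable along the leaves. It vanishes for $\theta=0$, and for $\theta=1$ it is the smooth function $Lx-x\circ f$. By Lemma \ref{lem:friedrichs} and the openness of $\W^+$, we may replace $v^\theta$ by a path of smooth functions with the same endpoints, keeping the corresponding maps $\bar w^\theta$ in $\W^+$. Put
$$
f^\theta(p)=f(p)\oplus v^\theta(p).
$$

Each $f^\theta$ is a $C^1$ homeomorphism. It preserves the unstable foliation of $f$, uniformly expands its leaves, and permutes the leaves in the same way as $f$. On the normal bundle of the foliation, its derivative is that of $f$ followed by a linear holonomy. In particular $f^\theta$ is a diffeomorphism.

We claim that $f^\theta$ uniformly contracts the normal bundle. Given $p$, form the shadow in $\R^3$ of the orbit of $\Phi(p)$ under $L+\bar w^\theta$, as in Section \ref{sec:patch}. Write it as $(L^jh(q))_j$. Since $\Phi-h$ is bounded, $(f^\theta)^j(p)=f^j(q)\oplus v_j$ for vectors $v_j$ bounded independently of $p$ and $j$. The normal derivative of $(f^\theta)^j$ at $p$ is therefore the normal derivative of $f^j$ at $q$, composed on both sides with holonomies along bounded paths in leaves. These holonomies have bounded derivatives, and the claim follows.

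By Lemma \ref{lem:criterion}, $f^\theta$ is a path in $\widetilde\A^1_L$. It starts at $f$ and ends at a map $f^1$ satisfying
\begin{equation}\label{eq:semiconj}
x\circ f^1=L\circ x.
\end{equation}

\subsection{Linearizing the stable direction}

The line field $\ker dx$ is smooth and transverse to the leaves of $f$. By \eqref{eq:semiconj} it is invariant under $f^1$, so $f^1$ contracts it uniformly.

Identify $E^s$ with $\R$. Since $\Phi$ is a homeomorphism, $h^s$ is strictly monotone on each fiber of $x$. Let $Y$ be the unit vector field in $\ker dx$ along which $h^s$ increases, and let $\phi_t$ be its flow. The function $h^s\circ\phi_1-h^s$ is periodic and positive, and $\pi^s-h^s$ is bounded. Hence $\pi^s\circ\phi_T-\pi^s>0$ everywhere for some large $T$. Put
$$
\hat x=\frac1T\int_0^T\pi^s\circ\phi_t\,dt.
$$
Then $\hat x-\pi^s$ is smooth and periodic, and $Y\hat x=(\pi^s\circ\phi_T-\pi^s)/T>0$. So $k=(x,\hat x)$ is a local diffeomorphism with $k-\mathrm{id}$ periodic. It covers a diffeomorphism of $\T^3$ homotopic to the identity.

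By \eqref{eq:semiconj},
$$
(kf^1k^{-1})^{-1}=L^{-1}+w'
$$
for a $C^1$ map $w':\T^3\to E^s$, and this map uniformly expands the lines parallel to $E^s$. We apply Theorem \ref{thm:patch} to $L^{-1}$, whose unstable space is the line $E^s$. The derivative of $L^{-1}+w'$ along $E^s$ is a nowhere zero scalar. It has the sign of $L^{-1}|_{E^s}$, because $w'$ is bounded. So $(1-t)w'$ is a homotopy in the space $\W$ for $L^{-1}$, and Theorem \ref{thm:patch} gives a homotopy from $w'$ to $0$ in $\W^+$.

After mollifying, and interpolating linearly at the initial point, this homotopy is continuous in the $C^1$ topology. The corresponding diffeomorphisms expand $E^s$ and act on $\R^3/E^s$ by the contraction $L^{-1}$. They are Anosov by Lemma \ref{lem:criterion}. Taking inverses and conjugating back, we obtain a homotopy in $\widetilde\A^1_L$ from $f^1$ to $k^{-1}Lk$.

\subsection{Removing the change of coordinates}

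We have deformed the family $f_z$ to the family $k_z^{-1}Lk_z$, where $k_z$ is a smooth diffeomorphism of $\R^3$ with $k_z-\mathrm{id}$ periodic. By Theorem \ref{thm:groups}(b), the space of such diffeomorphisms is weakly contractible. A null-homotopy of $k_z$ gives a homotopy in $\widetilde\A^\infty_L$ from $k_z^{-1}Lk_z$ to $L$. This completes the proof of Theorem \ref{thm:main}. \qed

\begin{remark}
The dimension enters the proof in three ways. Codimension one makes the unstable foliation $C^1$. Two-dimensional leaves allow us to use Theorem \ref{thm:KS} and Lemma \ref{lem:trapping}. The last step uses the homotopy type of $\Diff(\T^3)$. The argument of Section \ref{sec:patch} has no restriction on dimension: it applies whenever the conclusion of Proposition \ref{prop:periodic} holds.
\end{remark}

\section{Corollaries of Theorem \ref{thm:main}}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:paths}]
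An Anosov diffeomorphism of a three-manifold has codimension one. By the Franks--Newhouse theorem \cite{Franks,Newhouse}, the manifold is homeomorphic to $\T^3$, and hence diffeomorphic to it. Homotopic Anosov diffeomorphisms of $\T^3$ have the same linear part $L$, which is hyperbolic by Theorem \ref{thm:FM}. Both lie in the path connected space $\A^r_L$. The converse is clear.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inclusion}]
By Theorem \ref{thm:groups}(b), the affine maps $L+b$ include as a homotopy equivalence into the space of all smooth diffeomorphisms homotopic to $L$. This inclusion factors through $\A^\infty_L$, and the first factor is a homotopy equivalence by Theorem \ref{thm:main}. So the second factor is one as well.
\end{proof}

\end{document}
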